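\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem*{Definition}{Definition}

\newcommand\CC{{\mathbb C}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\NN{{\mathbb N}}
\newcommand\KK{{\mathbb K}}
\newcommand\OO{{\mathcal O}}
\newcommand\PP{{\mathcal P}}
\newcommand\DD{{\mathcal D}}
\newcommand\gr{\operatorname{gr}}
\newcommand\ch{\operatorname{ch}}
\newcommand\mc{\operatorname{mc}}
\newcommand\eps{\varepsilon}
\newcommand\dfn{\bf}

\begin{document}
\pagestyle{plain}

\title{Puzzle weights and (equivariant) motivic Schubert calculus
  of flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The puzzle rule of Knutson and Tao writes each equivariant Schubert
  structure constant of a Grassmannian as a sum of products of distinct
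  positive roots, one root for each equivariant piece. We show that a
  formula of this shape exists on every flag manifold of $GL_n$, and that
  it exists already for motivic Segre classes, which deform equivariant
  $K$-theory by a parameter $q$. The root $\alpha$ now has weight
  $(e^{-\alpha}-1)/(1-qe^{-\alpha})$. Allowing some monomial factors, the
  same holds on every $G/P$.

  The positivity theorems of Graham, Brion, Anderson--Griffeth--Miller and
  Sch\"urmann--Simpson--Wang for structure constants are all limits of this
  one. We also prove its analogue for the Molev--Sagan problem in three
  sets of variables.

  The proof realizes a structure constant as the Hilbert series of a single
  mixed Hodge module on a vector space. The coefficients in the formula are
  sums of Hodge numbers; we do not have a combinatorial rule for them.
\end{abstract}

\maketitle
\tableofcontents

\section{Summary of results}\label{sec:intro}

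In \cite{KT}, the equivariant cohomology of a Grassmannian in $\CC^n$ is
computed by puzzles. There is one position for an ``equivariant piece'' for
each pair $i<j$, and a piece in that position has weight $y_j-y_i$. Sorting
puzzles by their set $I$ of occupied positions, each structure constant
takes the form
\begin{equation}\label{eq:KT}
  \sum_I m_I \prod_{(i,j)\in I}(y_j-y_i), \qquad m_I\in\NN .
\end{equation}
That paper points toward flag manifolds, $K$-theory, and products in three
sets of variables. Later, Knutson and Zinn-Justin \cite{KZ1,KZ2} found that
puzzles naturally multiply a finer basis, the {\em motivic Segre classes} of
the Schubert cells, from which the older rules are obtained as limits. Their
rules cover flag manifolds with at most four steps.

We prove here that the form \eqref{eq:KT} persists for motivic Segre
classes, with any number of steps. We stress at the outset that we do not
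find tiles whose tilings count the $m_I$. That would include a
Littlewood--Richardson rule for arbitrary flag manifolds, a problem this
paper leaves open.

\subsection{Motivic Segre classes.}

Let $G$ be a connected complex reductive group, with opposite Borel
subgroups $B,B^-$, maximal torus $T=B\cap B^-$, and positive roots $\Phi^+$.
Let $X=G/P$ with $P\supseteq B$. For a minimal coset representative
$w\in W^P$, the cell $C_w:=BwP/P$ has dimension $\ell(w)$, and
$C^w:=B^-wP/P$ has codimension $\ell(w)$. For a vector bundle $E$ and a
smooth variety $Z$, put
$$ \lambda(E):=\sum_p(-q)^p[{\textstyle\bigwedge^p}E],
   \qquad \lambda_Z:=\lambda(\Omega^1_Z). $$

Let $C\subseteq X$ be smooth, irreducible, locally closed and $T$-stable. A
{\dfn model} of $C$ is a smooth irreducible projective $T$-variety $Z$, with
a $T$-stable simple normal crossing divisor $\partial$, and an equivariant
map $f:Z\to X$ taking $Z\setminus\partial$ isomorphically to $C$. Define
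$$ \mc_!(C):=f_*\big(\lambda(\Omega^1_Z(\log\partial))\cdot
   [\OO(-\partial)]\big), \qquad
   \mc_*(C):=f_*\lambda(\Omega^1_Z(\log\partial)) $$
in $K_T(X)[q]$. The {\dfn motivic Segre classes} of $C$ are
$$ s_\eps(C):=\mc_\eps(C)/\lambda_X, \qquad \eps\in\{!,*\}. $$
They live in $K_T(X)\otimes_{R(T)}\KK$, where $\KK$ is the fraction field of
$R(T)[q]$, and do not depend on the model.

For either choice of $\eps$, the classes $S_w:=s_\eps(C^w)$ form a basis, so
we can write
$$ S_uS_v=\sum_w c_{uv}^w\,S_w. $$
At $q=0$, the class $s_*(C^w)$ becomes the structure sheaf of the Schubert
variety $\overline{C^w}$, and $s_!(C^w)$ the ideal sheaf of its boundary.
All our results hold for both bases. We abbreviate
$$ d:=\ell(w)-\ell(u)-\ell(v). $$

\subsection{The weight of an equivariant piece.}

Define the {\dfn weight} of a root $\alpha$ to be
$$ A_\alpha:=\frac{e^{-\alpha}-1}{1-q\,e^{-\alpha}}. $$
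The main result of this paper is

\begin{Theorem}[Puzzle positivity on all flag manifolds]\label{thm:A}
  Let $X$ be any partial flag manifold of $GL_n$. For all $u,v,w$ there are
  polynomials $m_I(q)$ with nonnegative integer coefficients such that
  $$ (-1)^d\,c_{uv}^w=\sum_{I\subseteq\Phi^+}m_I(q)\prod_{\alpha\in I}A_\alpha. $$
\end{Theorem}

{\em Example.} On $\mathbb{CP}^2$, take $\eps=\,!$, index the cells by
codimension, and write $A_{ij}$ for the weight of the root $e_i-e_j$. The
restrictions to the three fixed points are
$$ S_1=\big(0,\,-A_{12},\,-A_{13}(1+A_{23})\big),\qquad
   S_2=\big(0,\,0,\,A_{13}A_{23}\big). $$
The linear relation among the roots deforms to
$$ A_{13}=A_{12}+A_{23}+(1+q)A_{12}A_{23}+qA_{12}A_{13}A_{23}, $$
and with it one finds
$$ S_1^2=-A_{12}\,S_1+
   (1+A_{23})\big(1+A_{13}+(1+q)A_{12}+qA_{12}A_{13}\big)\,S_2. $$
Because of such relations the $m_I$ are not unique, as was already the case
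in \eqref{eq:KT}.

For other groups we must allow one more kind of factor.

\begin{Definition}
  Let $\Gamma$ be a set of roots. An element of $\KK$ is
  {\dfn $\Gamma$-positive} if it is a finite (possibly empty) sum of terms
  \begin{equation}\label{eq:term}
    q^p\,e^\mu\prod_{\alpha\in I}A_\alpha\prod_{\alpha\in J}(1+A_\alpha),
  \end{equation}
  where $p\in\NN$, the sets $I,J\subseteq\Gamma$ are disjoint, and $\mu$ is
  a point of the root lattice of the form
  $\sum_{\alpha\in J}\theta_\alpha\alpha$ with all $\theta_\alpha\in[0,1]$.
\end{Definition}

\begin{Theorem}[Positivity in all Lie types]\label{thm:G}
  On every $G/P$, the element $(-1)^d c_{uv}^w$ is $\Phi^+$-positive.
\end{Theorem}

There are three limits to take. First, substitute
$e^\alpha\mapsto e^{\tau\alpha}$ and $q\mapsto e^{\tau\hbar}$, and let
$\tau\to0$. Then $s_!(C^w)$ becomes the equivariant
Segre--Schwartz--MacPherson (SSM) class of the cell, homogenized by $\hbar$.

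\begin{Corollary}\label{cor:ssm}
  On every $G/P$, the structure constants of the equivariant SSM classes
  have the form
  $$ (-1)^d\sum_{I\subseteq\Phi^+}m_I\prod_{\alpha\in I}
     \frac{\alpha}{\hbar-\alpha},\qquad m_I\in\NN. $$
  Such a constant is zero if and only if the corresponding motivic constant
  is zero.
\end{Corollary}

When $d\leq0$, the coefficient of $\hbar^{d}$ at $\hbar=\infty$ gives
Graham's theorem \cite{G}. Second, we can set $q=0$.

\begin{Corollary}\label{cor:K}
  In $K_T(G/P)$, the structure constants of the Schubert structure sheaves,
  multiplied by $(-1)^d$, lie in
  $\NN[e^{-\alpha}-1:\alpha\hbox{ simple}]$. For $GL_n$ they are sums of
  products $\prod_{\alpha\in I}(e^{-\alpha}-1)$ over sets
  $I\subseteq\Phi^+$ of {\em distinct} roots.
\end{Corollary}

The first sentence is the theorem of Anderson, Griffeth and Miller
\cite{AGM}. Third, we can forget the torus.

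\begin{Corollary}\label{cor:noneq}
  Nonequivariantly, $(-1)^dc_{uv}^w\in\NN[q]$.
\end{Corollary}

At $q=0$ this is Brion's theorem \cite{Br}. At $q=1$ it is the theorem of
Sch\"urmann, Simpson and Wang \cite{SSW} on nonequivariant SSM classes.

The same argument applies to the classes of affine subvarieties, for
instance $T$-orbits and open Richardson varieties in $G/B$.

\begin{Theorem}[Affine subvarieties expand positively]\label{thm:aff}
  Let $C\subseteq G/P$ be smooth, irreducible, locally closed, $T$-stable
  and affine. Write $s_\eps(C)=\sum_w b_w\,s_\eps(C_w)$. Then
  $(-1)^{\dim C-\ell(w)}b_w$ is $\Phi^+$-positive.
\end{Theorem}

\subsection{Earlier work, and the plan of the paper.}

As far as we know, positivity for equivariant motivic Segre classes has
until now been available only through the explicit puzzle rules originating
in \cite{KZ2}. The four theorems quoted above are the closest results valid
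for all $G/P$. In equivariant cohomology, refinements of Graham's theorem
that control which roots appear, and how often, are due to Anderson \cite{A}
and to Gao and Xiong \cite{GX}.

Moving one cell by a unipotent group to obtain transversality is in the
spirit of \cite{Br,AGM}. Perverse sheaves are used to prove positivity of
Segre classes in \cite{AMSS2,SSW}. Applying Artin vanishing twice, to a
sheaf with mixed boundary conditions, is the idea of Beilinson's ``basic
lemma'' \cite{Be}. What we add is the expression of a structure constant as
the Hilbert series of one Hodge module, and the observation that Saito's
axioms split any such series into the weights $A_\alpha$.

Section \ref{sec:segre} writes an intersection number of Segre classes as a
pushforward to a unipotent group $N$. Section \ref{sec:hodge} shows that
this pushforward is a single Hodge module, and section \ref{sec:vector}
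takes that module apart one root at a time. The statements above are
deduced in section \ref{sec:proofs}. Finally, section \ref{sec:ms} treats
the Molev--Sagan problem, where the triangle of positions is replaced by an
$n\times n$ diamond.

\section{Motivic Segre classes, especially of transverse intersections}
\label{sec:segre}

\subsection{Generalities.}

Models exist by equivariant resolution of singularities. If a connected
subgroup of $G$ containing $T$ stabilizes $C$, the model can be chosen
equivariant for that subgroup. In any model
$f^{-1}(C)=Z\setminus\partial$, because $Z\setminus\partial$ is proper over
$C$, hence closed as well as dense in $f^{-1}(C)$.

Let $D_1,D_2,\ldots$ be the components of $\partial$. The exact sequence
$$ 0\to\Omega^p_Z(\log\partial)(-\partial)\to\Omega_Z^p\to
   \bigoplus_a\Omega^p_{D_a}\to\bigoplus_{a<b}\Omega^p_{D_a\cap D_b}\to\cdots $$
identifies $\mc_!(C)$ with the equivariant motivic Chern class of
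$C\hookrightarrow X$ at $y=-q$ \cite{BSY,AMSS1,FRW}. In particular it is
independent of the model. So is $\mc_*(C)$, since Serre duality exchanges
$\Omega^p_Z(\log\partial)$ with
$\Omega_Z^{\dim Z-p}(\log\partial)(-\partial)$.

The ring $K_T(X)$ is free of rank $|W^P|$ over $R(T)$, and
$\lambda_X\equiv1$ modulo $q$. Hence $\lambda_X$ is invertible over $\KK$,
with inverse regular at $q=0$. We will use the functional
$$ \langle\gamma\rangle:=\chi_T(X,\lambda_X\cdot\gamma)\in\KK . $$

\subsection{A product formula.}

A {\dfn stratum} of $(Z,\partial)$ is a connected component of an
intersection of components of $\partial$; we include $Z$ itself. Call maps
$f_i:(Z_i,\partial_i)\to X'$, for $0\leq i\leq r$, to a smooth variety
{\dfn transverse} if every product of strata maps to $(X')^{r+1}$
transversely to the small diagonal.

In that case the fiber product $Y$ is smooth of the expected dimension (or
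empty), and the pullbacks of the $\partial_i$ add up to a simple normal
crossing divisor $\partial$ on $Y$. Given symbols $\eps_i\in\{!,*\}$, write
$\partial=\partial_!+\partial_*$, where $\partial_\eps$ collects the
pullbacks with $\eps_i=\eps$. Put
$$ \Lambda_Y:=\lambda(\Omega^1_Y(\log\partial))\cdot[\OO(-\partial_!)]. $$

\begin{Lemma}\label{lem:product}
  Let the $f_i$ be transverse, proper and $T$-equivariant, and let
  $h:Y\to X'$ be the natural map. Define $\mc_{\eps_i}(f_i)$ by the formulae
  of section \ref{sec:intro}. Then
  $$ \lambda_{X'}^{\,r}\cdot h_*\Lambda_Y=\prod_{i=0}^r\mc_{\eps_i}(f_i). $$
\end{Lemma}

\begin{proof}
  The variety $Y\subseteq\prod Z_i$ is the transverse preimage of the small
  diagonal, so its conormal bundle $\mathcal C$ has class
  $r\,[h^*\Omega^1_{X'}]$. At any point of $Y$, local equations for $Y$ and
  for the boundary components through that point form part of a coordinate
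  system. This gives an exact sequence
  $$ 0\to\mathcal C\to\bigoplus_i\Omega^1_{Z_i}(\log\partial_i)\big|_Y
     \to\Omega^1_Y(\log\partial)\to0. $$
  Let $E$ be the exterior product of the classes on the $Z_i$ that push
  forward to the $\mc_{\eps_i}(f_i)$. By the sequence,
  $E|_Y=h^*\lambda_{X'}^r\cdot\Lambda_Y$. Transverse squares are
  Tor-independent, so $h_*(E|_Y)$ is the restriction of $(\prod f_i)_*E$ to
  the diagonal. Now apply the projection formula.
\end{proof}

\subsection{Moving one factor.}\label{ssec:setup}

Through the end of section \ref{sec:vector} we fix
\begin{itemize}
\item smooth irreducible locally closed $T$-stable subvarieties
  $C_0,\ldots,C_r$ of $X$, with models $f_i:(Z_i,\partial_i)\to X$ and
  symbols $\eps_i\in\{!,*\}$;
\item a unipotent subgroup $N\subseteq G$ normalized by $T$, with set of
  roots $\Gamma=\{\gamma_1,\ldots,\gamma_m\}$.
\end{itemize}
We make two assumptions.
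\begin{enumerate}
\item[(a)] Every $C_i$ is affine, and both symbols occur among the $\eps_i$.
\item[(b)] The map $N\times Z_0\to X$, $(g,z)\mapsto gf_0(z)$, and the maps
  $f_1,\ldots,f_r$ are transverse.
\end{enumerate}
Put
$$ c:=\big\langle s_{\eps_0}(C_0)\cdots s_{\eps_r}(C_r)\big\rangle,
   \qquad d:=\sum_i\dim C_i-r\dim X. $$
All the theorems will follow from

\begin{Proposition}\label{prop:main}
  Under (a) and (b), the element $(-1)^dc$ is $\Gamma$-positive.
\end{Proposition}

Let $T$ act on $N$ by conjugation. The exponential map identifies $N$ with a
vector space, whose coordinate functions $t_1,\ldots,t_m$ have characters
$\zeta_i:=e^{-\gamma_i}$. Thus $\lambda_N=\prod_i(1-q\zeta_i)$. The
$\gamma_i$ lie in an open half-space, since $TN$ is contained in a Borel
subgroup.

Let $Y$ be the fiber product of the maps in (b). It has dimension $m+d$, and
comes with projective maps $h:Y\to N\times X$ and $\pi:Y\to N$.

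\begin{Lemma}\label{lem:push}
  In $K_T(N)[q]=R(T)[q]$ we have $\pi_*\Lambda_Y=\lambda_N\cdot c$.
\end{Lemma}

\begin{proof}
  Let $X':=N\times X$, with the equivariant automorphism $a(g,x):=(g,gx)$.
  Then $Y$ is also the fiber product over $X'$ of the varieties
  $N\times Z_i$, mapped by $a\circ(1\times f_0)$ and by $1\times f_i$ for
  $i>0$. Transversality of these maps is a restatement of (b).

  Restriction to $\{1\}\times X$ identifies $K_T(X')$ with $K_T(X)$. Since
  $a$ is the identity there, it acts trivially on $K_T(X')$. Lemma
  \ref{lem:product} therefore reads
  $$ (\lambda_N\lambda_X)^r\,h_*\Lambda_Y
     =\lambda_N^{r+1}\prod_i\mc_{\eps_i}(C_i). $$
  So $h_*\Lambda_Y=\lambda_N\lambda_X\prod_i s_{\eps_i}(C_i)$, and we push
  this forward to $N$.
\end{proof}

\section{Affine varieties, and a single Hodge module}\label{sec:hodge}

\subsection{What we need from Hodge theory.}

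We use left $\DD$-modules with increasing filtrations. Three parts of
Saito's theory of algebraic mixed Hodge modules \cite{S1,S2} are required.

\medskip\noindent{\bf (H1) Normal crossings} \cite[\S3]{S2}.
Let $Y$ be smooth of dimension $n$, with a simple normal crossing divisor
$\partial=\partial_!+\partial_*$. Let
$k:Y\setminus\partial\to Y\setminus\partial_*$ and
$j:Y\setminus\partial_*\to Y$ be the inclusions. The perverse sheaf
$$ \PP:=Rj_*k_!\QQ[n] $$
underlies a mixed Hodge module. Its filtered de Rham complex is filtered
quasi-isomorphic to $\Omega_Y^\bullet(\log\partial)(-\partial_!)[n]$,
filtered by degree. The Verdier dual of $\PP$ is given by the same formula
with $\partial_!$ and $\partial_*$ exchanged.%
\footnote{The $\DD$-module is $\DD_Y\otimes_{\DD_Y(-\log\partial)}
\OO(\partial_*)$, filtered by order. Locally it is an exterior product of
modules in one variable.}

\medskip\noindent{\bf (H2) Direct images} \cite[\S2.3]{S1},
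\cite[Theorem 2.14]{S2}.
Let $\pi:Y\to N$ be projective, with $N$ smooth of dimension $m$. The
filtered direct image of the module in (H1) is $R\pi_*$ of the complex
having
$$ K^i:=\Omega^i_Y(\log\partial)(-\partial_!)\otimes
   \pi^*(\DD_N\otimes\omega_N^{-1}) $$
in degree $i-n$, where $F_kK^i$ uses the differential operators of order at
most $k+i-m$. This direct image is {\em strict}: taking cohomology commutes
with $\gr^F$. Its $j$th cohomology underlies a mixed Hodge module, with
perverse sheaf ${}^p\mathcal H^jR\pi_*\PP$.

\medskip\noindent{\bf (H3) The $V$-filtration} \cite[\S\S3.1--3.2]{S1},
\cite[\S2]{S2}.
Let $(M,F)$ underlie a mixed Hodge module on a vector space, and let $t$ be
a coordinate. The Kashiwara--Malgrange filtration $V^\beta M$ along $t=0$ is
decreasing, exhaustive, discretely indexed by $\beta\in\QQ$, and functorial
in the $\DD$-module $M$. The operator $t\partial_t-\beta$ is nilpotent on
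$\gr_V^\beta M$. With the induced filtrations, there are isomorphisms
\begin{align}
  t&:F_kV^\beta M\xrightarrow{\ \sim\ }F_kV^{\beta+1}M
     &&\hbox{for }\beta>-1, \label{eq:t}\\
  \partial_t&:F_k\gr_V^\beta M\xrightarrow{\ \sim\ }
     F_{k+1}\gr_V^{\beta-1}M &&\hbox{for }\beta<0. \label{eq:dt}
\end{align}
Up to a shift of $F$, the modules $\bigoplus_{-1<\beta\leq0}\gr^\beta_VM$
and $\gr_V^{-1}M$ underlie mixed Hodge modules on $\{t=0\}$. They are the
nearby cycles and the unipotent vanishing cycles.

\medskip
Say that a filtered $\DD$-module is {\dfn of Hodge type} if it is a direct
summand of one underlying a mixed Hodge module. By functoriality,
\eqref{eq:t} and \eqref{eq:dt} hold for such modules too, and their
$\gr_V^\beta$ for $-1\leq\beta\leq0$ are again of Hodge type.

\subsection{Only one cohomology sheaf.}

We return to the setting of section \ref{ssec:setup}. Assumption (a) is used
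in the next lemma.

\begin{Lemma}\label{lem:perverse}
  The complex $R\pi_*\PP$ is a perverse sheaf on $N$.
\end{Lemma}

\begin{proof}
  Put $C_0':=a(N\times C_0)$, and $C_i':=N\times C_i$ for $i>0$. Let
  $E\subseteq N\times X$ be the intersection of those $C_i'$ with
  $\eps_i=*$. By (a) there is at least one of them, and each is affine. So
  $E$ is affine, and the projection $p:E\to N$ is an affine morphism.

  We have $Y\setminus\partial_*=h^{-1}(E)$, so $h$ restricts to a proper map
  $Y\setminus\partial_*\to E$. Therefore
  \begin{equation}\label{eq:artin}
    R\pi_*\PP=Rp_*\big((hk)_!\QQ[m+d]\big).
  \end{equation}
  The map $hk$ is a locally closed embedding of a variety of dimension
  $m+d$, so $(hk)_!\QQ[m+d]$ lies in perverse degrees $\leq0$. By Artin's
  theorem \cite[4.1.1]{BBD}, so does its direct image under the affine map
  $p$.

  Since $\pi$ is proper, the Verdier dual of $R\pi_*\PP$ is the analogous
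  complex with all the symbols exchanged. Assumption (a) is symmetric in the
  two symbols, so this dual also lies in perverse degrees $\leq0$.
\end{proof}

By (H2) and the Riemann--Hilbert correspondence, the filtered direct image
has cohomology in degree $0$ only. Let $(M,F)$ be its module of global
sections, a filtered module over the Weyl algebra in $t_1,\ldots,t_m$.

The $\DD$-module in (H1) is strongly $T$-equivariant with a $T$-stable
filtration, and these properties pass to direct images along equivariant
maps. Concretely, $M$ is a rational representation of $T$, compatibly with
the Weyl algebra action and with $F$, and
\begin{equation}\label{eq:euler}
  \xi\in\operatorname{Lie}T\quad\hbox{acts on $M$ as}\quad
  -\sum_i\gamma_i(\xi)\,t_i\partial_{t_i}.
\end{equation}

\subsection{Hilbert series.}

Let $\widehat R$ be the ring of formal sums of characters of $T$ supported
on finitely many translates of the monoid generated by the $\zeta_i$. Since
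the $\gamma_i$ lie in an open half-space, a finitely generated equivariant
$\CC[t_1,\ldots,t_m]$-module $L$ has finite-dimensional weight spaces and a
character $\ch L\in\widehat R$. Its class in $K_T(N)=R(T)$ is
$\ch L\cdot\prod_i(1-\zeta_i)$. Define the {\dfn Hilbert series}
$$ H(M):=\sum_k\ch(\gr^F_kM)\,q^{-k}\ \in\ \widehat R((q^{-1})). $$

\begin{Lemma}\label{lem:hilbert}
  Expanding $c$ in powers of $q^{-1}$, we have
  $$ (-1)^dc=H(M)\prod_{i=1}^m(1-\zeta_i). $$
\end{Lemma}

\begin{proof}
  By strictness and lemma \ref{lem:perverse}, the class of $\gr^F_kM$ in
  $K_T(N)$ is $\sum_i(-1)^{i-m-d}\pi_*[\gr^F_kK^i]$. The tangent bundle of
  $N$ is trivial with characters $\zeta_1^{-1},\ldots,\zeta_m^{-1}$. So
  \begin{align*}
    \sum_k[\gr^F_kK^i]\,q^{-k}
    &=[\Omega^i_Y(\log\partial)(-\partial_!)]\;q^{i-m}
      \prod_{l=1}^m\frac{\zeta_l^{-1}}{1-q^{-1}\zeta_l^{-1}}\\
    &=[\Omega^i_Y(\log\partial)(-\partial_!)]\;q^i\,\frac{(-1)^m}{\lambda_N}.
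  \end{align*}
  Summing over $i$ with signs gives $(-1)^d\pi_*\Lambda_Y/\lambda_N$. By
  lemma \ref{lem:push} this is $(-1)^dc$.
\end{proof}

\section{One root at a time: the proof of proposition \ref{prop:main}}
\label{sec:vector}

We now show where the weights $A_\alpha$ come from.

\begin{Lemma}\label{lem:step}
  Let $(M,F)$ be of Hodge type on $N$, or on a coordinate subspace of $N$,
  with a compatible rational $T$-action preserving $F$. Let $t$ be one of
  the coordinates on that space, with character $\zeta=e^{-\gamma}$. Put
  $H_\beta:=H(\gr_V^\beta M)$. Then
  $$ (1-\zeta)\,H(M)=H_0+(1+A_\gamma)\sum_{-1<\beta<0}H_\beta
     +q\zeta A_\gamma\,H_{-1}. $$
\end{Lemma}

\begin{proof}
  The torus only rescales $t$, so by uniqueness it preserves the
  $V$-filtration. Fix $k$ and a weight space of $F_kM$, which is
  finite-dimensional. It is contained in $V^\beta M$ for $\beta\ll0$. By
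  \eqref{eq:t} we have $F_kV^{j}M\subseteq t^jF_kM$ for $j\in\NN$, so by the
  half-space condition the weight space meets $V^\beta M$ in zero for
  $\beta\gg0$. Hence, coefficient by coefficient,
  $$ H(M)=\sum_{\beta\in\QQ}H_\beta. $$

  The operators $t$ and $\partial_t$ have characters $\zeta$ and
  $\zeta^{-1}$. So \eqref{eq:t} and \eqref{eq:dt} give
  $$ H_{\beta+1}=\zeta H_\beta\quad(\beta>-1),\qquad
     H_{\beta-1}=(q\zeta)^{-1}H_\beta\quad(\beta<0). $$
  We sum the resulting geometric series. The nonnegative integers
  contribute $H_0/(1-\zeta)$. The negative integers contribute
  $H_{-1}\,q\zeta/(q\zeta-1)$. For $-1<\beta<0$, the coset $\beta+\ZZ$
  contributes
  $$ H_\beta\Big(\frac1{1-\zeta}+\frac1{q\zeta-1}\Big). $$
  Finally multiply by $1-\zeta$, and use $A_\gamma=(1-\zeta)/(q\zeta-1)$.
\end{proof}

\begin{proof}[Proof of proposition \ref{prop:main}]
  Let $M$ be the module of section \ref{sec:hodge}. For
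  $\beta=(\beta_1,\ldots,\beta_m)\in([-1,0]\cap\QQ)^m$, let $M_\beta$ be
  obtained from $M$ by taking $\gr_V^{\beta_1}$ along $t_1$, then
  $\gr_V^{\beta_2}$ along $t_2$, and so on. It is of Hodge type on a point,
  so it is a finite-dimensional filtered vector space. Only finitely many
  $M_\beta$ are nonzero.

  After the $i$th step, $t_i\partial_{t_i}$ is an endomorphism of a
  $\DD$-module in the remaining variables, so it preserves all the later
  $V$-filtrations. Thus the commuting operators $t_i\partial_{t_i}$ act on
  $M_\beta$, the $i$th with single eigenvalue $\beta_i$. By
  \eqref{eq:euler}, the only weight of $T$ on $M_\beta$ is
  $-\sum_i\beta_i\gamma_i$. If $M_\beta\neq0$, this weight is in the root
  lattice, because the center of $G$ acts trivially on the whole
  construction.

  Put $I:=\{i:\beta_i=-1\}$, $J:=\{i:-1<\beta_i<0\}$, and
  $\mu:=-\sum_{i\in J}\beta_i\gamma_i$. Then $M_\beta$ has character
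  $e^\mu\prod_{i\in I}\zeta_i^{-1}$. Lemma \ref{lem:hilbert} and $m$
  applications of lemma \ref{lem:step} give
  \begin{equation}\label{eq:formula}
    (-1)^dc=\sum_{\beta,\,k}\dim(\gr_k^FM_\beta)\;q^{|I|-k}\,e^\mu
    \prod_{i\in I}A_{\gamma_i}\prod_{i\in J}(1+A_{\gamma_i}).
  \end{equation}
  After multiplication by $\lambda_N$ both sides are Laurent polynomials, so
  this is an identity in $\KK$.

  It remains to exclude negative powers of $q$. Suppose the least exponent
  $p=|I|-k$ that occurs is negative. Multiply \eqref{eq:formula} by $q^{-p}$
  and set $q=0$. The left side becomes zero, since $c$ is regular at $q=0$.
  The right side becomes a nonempty sum of products of $e^\mu$,
  $\zeta_i-1$ and $\zeta_i$. At a positive real point of $T$ with every
  $\zeta_i>1$, which exists by the half-space condition, this sum is
  positive. This is a contradiction.
\end{proof}

For $GL_n$ we can round the fractional exponents.

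\begin{Lemma}\label{lem:round}
  For $G=GL_n$, every $\Gamma$-positive element has the form
  $\sum_{I\subseteq\Gamma}m_I(q)\prod_{\alpha\in I}A_\alpha$ with
  $m_I\in\NN[q]$.
\end{Lemma}

\begin{proof}
  Consider a term \eqref{eq:term}. View each root $e_i-e_j\in J$ as a
  directed edge on the vertex set $\{1,\ldots,n\}$. Then $\theta$ is a flow
  with values in $[0,1]$, whose divergence $\mu$ is integral. No vertex can
  meet exactly one edge with $\theta_\alpha\notin\ZZ$, so if there are such
  edges, they contain an (undirected) cycle. Push flow around that cycle
  until some value reaches $0$ or $1$. Repeating, we obtain
  $\mu=\sum_{\alpha\in J'}\alpha$ for some $J'\subseteq J$.

  Since $e^\alpha(1+A_\alpha)=1+qA_\alpha$, the term equals
  $$ q^p\prod_{\alpha\in I}A_\alpha\prod_{\alpha\in J'}(1+qA_\alpha)
     \prod_{\alpha\in J\setminus J'}(1+A_\alpha). $$
  As $I$ and $J$ are disjoint, this expands into squarefree monomials.
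\end{proof}

\section{Schubert cells, and the proofs of the theorems}\label{sec:proofs}

Choose $B$-equivariant models for the cells $C_w$, and $B^-$-equivariant
models for the cells $C^u$. Write $\mathfrak b,\mathfrak b^-$ for the Lie
algebras, and $U$ for the unipotent radical of $B$. The strata are stable
under the connected groups $B$ and $B^-$ respectively, which has two
consequences.
\begin{enumerate}
\item[(i)] The models of $C^u$ and $C_w$ are transverse. Indeed, over
  $x\in X$ the images of the tangent spaces of two strata contain
  $\mathfrak b^-\cdot x$ and $\mathfrak b\cdot x$, and these span $T_xX$.
\item[(ii)] If $\Sigma$ is a stratum of the model of $C^v$, then
  $U\times\Sigma\to X$ is a submersion. At a point $(g,z)$ over $x$, the
  image of the differential contains
  $\operatorname{Ad}_g(\operatorname{Lie}U+\mathfrak b^-)\cdot x=T_xX$.
\end{enumerate}

Write $\bar\eps$ for the symbol opposite to $\eps$. The following duality is
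known \cite{AMSS1,MNS}; we include the short proof that our setup provides.

\begin{Lemma}\label{lem:dual}
  $\big\langle s_\eps(C^u)\,s_{\bar\eps}(C_w)\big\rangle=\delta_{uw}$.
\end{Lemma}

\begin{proof}
  By (i), we are in the setting of section \ref{ssec:setup} with $N$
  trivial. If $u=w$, then $Y$ is a single reduced point with no boundary,
  and lemma \ref{lem:push} gives $1$.

  Let $u\neq w$. By lemma \ref{lem:hilbert} it suffices to show that
  \eqref{eq:artin} vanishes. Here $E$ is whichever of the two cells has the
  symbol $*$, and \eqref{eq:artin} is the cohomology on $E$ of the constant
  sheaf of $C^u\cap C_w$, extended by zero. A one-parameter subgroup of $T$
  contracts $E$ to its $T$-fixed point, and the sheaf is $T$-equivariant. So
  the cohomology equals the stalk at that point. This stalk is zero, as the
  point does not lie in the other cell.
\end{proof}

Since $K_T(X)$ has rank $|W^P|$, the two families are dual bases over $\KK$.

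\begin{proof}[Proof of theorems \ref{thm:A}, \ref{thm:G} and \ref{thm:aff}]
  By lemma \ref{lem:dual},
  $$ c_{uv}^w=\big\langle s_\eps(C^v)\,s_\eps(C^u)\,
     s_{\bar\eps}(C_w)\big\rangle. $$
  Apply proposition \ref{prop:main} with $N=U$ and $C_0=C^v$. Cells are
  affine spaces, so (a) holds, and (b) follows from (i) and (ii). The
  integer $d$ of section \ref{ssec:setup} is $\ell(w)-\ell(u)-\ell(v)$. This
  proves theorem \ref{thm:G}, and lemma \ref{lem:round} gives theorem
  \ref{thm:A}.

  Likewise $b_w=\langle s_{\bar\eps}(C^w)\,s_\eps(C)\rangle$. Take $N=U$ and
  $C_0=C^w$. Now (b) follows from (ii) alone, and $d=\dim C-\ell(w)$. This
  proves theorem \ref{thm:aff}.
\end{proof}

\begin{proof}[Proof of the corollaries]
  For corollary \ref{cor:ssm}, recall that $\mc_!(C^w)$ is an alternating
  sum of classes $f_*\lambda_\Sigma$ over the strata $\Sigma$ of a model. By
  Riemann--Roch, $f_*\lambda_\Sigma/\lambda_X$ tends to
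  $$ f_*\prod_a(a-\hbar)\Big/\prod_b(b-\hbar) $$
  as $\tau\to0$, where $a$ and $b$ run over the Chern roots of the tangent
  bundles of $\Sigma$ and $X$. At $\hbar=-1$ the alternating sum of these
  limits is the SSM class. Meanwhile $q^pe^\mu\to1$ and
  $A_\alpha\to\alpha/(\hbar-\alpha)$, which gives the stated form. The limit
  of each term \eqref{eq:term} is positive where $0<\alpha<\hbar$ for all
  $\alpha\in\Phi^+$, so a nonempty sum of terms has nonzero limit.

  For corollary \ref{cor:K}, Schubert varieties have rational singularities,
  so $s_*(C^w)$ specializes at $q=0$ to $[\OO_{\overline{C^w}}]$. A term
  \eqref{eq:term} specializes to zero or to
  $$ e^{-\nu}\prod_{\alpha\in I}(e^{-\alpha}-1),\qquad
     \nu:=\sum_{\alpha\in J}(1-\theta_\alpha)\alpha. $$
  Both $\nu$ and the roots in $I$ are nonnegative integer combinations of
  simple roots, which gives the first claim. The second is theorem
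  \ref{thm:A} at $q=0$.

  For corollary \ref{cor:noneq}, forgetting the torus sends every $e^\mu$ to
  $1$ and every $A_\alpha$ to $0$.
\end{proof}

\section{The Molev--Sagan problem}\label{sec:ms}

Molev and Sagan \cite{MS} multiply two factorial Schur functions that have
different sets of equivariant parameters. In \cite{KT} this is named
``triple Schubert calculus'', and is computed by puzzles on a diamond, with
one position for an equivariant piece for each pair $(y_i,z_j)$. The
extensions to $K$-theory and to flag manifolds are raised there. In
cohomology, positivity on flag manifolds was conjectured by Samuel
\cite{Sam} and proved by Gao and Xiong \cite{GX}, who work in
$\CC^n\oplus\CC^n$. We borrow their doubling, and prove the motivic
statement.

Let $G=GL_{2n}$, and let $X$ be the variety of flags
$F_1\subset\cdots\subset F_n$ in $\CC^n\oplus\CC^n$ with $\dim F_i=i$. Its
points are $2n\times n$ matrices $\binom{M_1}{M_2}$ of rank $n$, modulo the
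right action of the upper triangular group $B_n$. Denote the characters of
$T$ on the two summands by $y_1,\ldots,y_n$ and $z_1,\ldots,z_n$, written
multiplicatively. Let $\sigma\in G$ exchange the summands. For permutations
$u,v$ of $\{1,\ldots,n\}$ we have
$$ C^u=\{M_1\in B_n^-uB_n\},\qquad \sigma C^v=\{M_2\in B_n^-vB_n\}. $$
Define $e_{uv}^w$ by
$$ s_\eps(C^u)\,s_\eps(\sigma C^v)=\sum_{w\in W^P}e_{uv}^w\,s_\eps(C^w). $$

\begin{Theorem}[Positivity in three sets of variables]\label{thm:triple}
  There are polynomials $m_I\in\NN[q]$ such that
  $$ (-1)^d\,e_{uv}^w=\sum_{I\subseteq\{1,\ldots,n\}^2}m_I(q)
     \prod_{(i,j)\in I}\frac{y_i-z_j}{z_j-q\,y_i}. $$
\end{Theorem}

\begin{proof}
  By lemma \ref{lem:dual},
  $e_{uv}^w=\langle s_{\bar\eps}(C_w)\,s_\eps(C^u)\,s_\eps(\sigma C^v)\rangle$.
  This time we move $C_0=C_w$, using the group $N$ of block matrices
  $\left(\begin{smallmatrix}1&0\\ *&1\end{smallmatrix}\right)$. Its
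  coordinate functions have characters $y_i/z_j$, so the weights of its
  roots are the fractions in the statement. Assumption (a) is clear. By
  proposition \ref{prop:main} and lemma \ref{lem:round}, it remains to
  arrange (b).

  The cells $C^u$ and $\sigma C^v$ are stable under
  $$ Q_1=\begin{pmatrix}B_n^-&0\\ *&GL_n\end{pmatrix}
     \quad\hbox{and}\quad
     Q_2=\begin{pmatrix}GL_n&*\\ 0&B_n^-\end{pmatrix} $$
  respectively. Choose models $Z_1,Z_2$ equivariant for these groups, and a
  $B$-equivariant model $Z_0$ of $C_w$. The Lie algebras of $Q_1$ and $Q_2$
  span $\mathfrak{gl}_{2n}$, so $Z_1$ and $Z_2$ are transverse as in (i).

  The strata of $Z_1\times_XZ_2$ are stable under the group $N'$ of block
  diagonal lower unitriangular matrices, which lies in $Q_1\cap Q_2$.
  Suppose one of them meets the image of $(g,z)\in N\times Z_0$ at $x\in X$.
  The images of the tangent spaces of the two strata together contain
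  $$ (\operatorname{Lie}N'+\operatorname{Lie}N
     +\operatorname{Ad}_g\mathfrak b)\cdot x. $$
  The first two summands add up to the strictly lower triangular matrices,
  which are stable under $\operatorname{Ad}_g$. So the whole sum is
  $\mathfrak{gl}_{2n}\cdot x=T_xX$. This proves (b).
\end{proof}

Let $\mathfrak G_w(x;y)$ be the double Grothendieck polynomials, normalized
so that $\mathfrak G_{21}=1-x_1/y_1$. As $w$ runs over all finitely
supported permutations, they form a basis of the polynomials in $x$ over the
Laurent polynomials in $y$. So there is a finite expansion
$$ \mathfrak G_u(x;y)\,\mathfrak G_v(x;z)
   =\sum_w g_{uv}^w(y,z)\,\mathfrak G_w(x;y). $$

\begin{Corollary}
  For all permutations $u,v,w$, the coefficient $(-1)^dg_{uv}^w$ is a sum of
  products $\prod_{(i,j)\in I}(y_i/z_j-1)$, each over a set $I$ of distinct
  pairs.
\end{Corollary}

\begin{proof}
  Choose $n$ so that every permutation in the expansion fixes all $i>n$, and
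  every variable has index at most $n$. Put $x_i=[F_i/F_{i-1}]$. The closure
  of $C^w$ is the smooth pullback, via $M_1$, of a matrix Schubert variety.
  So its structure sheaf has class $\mathfrak G_w(x;y)$ \cite{KM}. In the
  same way, $\mathfrak G_v(x;z)$ is the class of the closure of
  $\sigma C^v$. Hence $g_{uv}^w$ is $e_{uv}^w$ for $\eps=*$ at $q=0$, and
  theorem \ref{thm:triple} applies.
\end{proof}

The smallest case is
$$ \mathfrak G_{21}(x;z)=-\Big(\frac{y_1}{z_1}-1\Big)
   +\Big(1+\Big(\frac{y_1}{z_1}-1\Big)\Big)\,\mathfrak G_{21}(x;y). $$

\end{document}
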